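\documentclass[10pt]{amsart}
\usepackage[a4paper,marginratio=1:1]{geometry}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}

\title{Harmonic homeomorphisms between negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Answering a question of Gabai, we show that in every dimension at least three a harmonic homeomorphism between closed negatively curved manifolds can fail to be a diffeomorphism. In infinitely many dimensions the two manifolds need not even be diffeomorphic.
\end{abstract}

\maketitle

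\section*{Introduction}

A homotopy equivalence between closed negatively curved manifolds is homotopic to a harmonic map~\cite{ES}. For surfaces this map is a diffeomorphism~\cite{Sampson,SY1}, while in high dimensions it need not be injective~\cite{FOR}. Gabai asked whether loss of injectivity is the only thing that can go wrong: must a harmonic \emph{homeomorphism} between closed negatively curved manifolds be a diffeomorphism? The question is recorded by Farrell and Ontaneda~\cite[Introduction and Remark 2]{FO}. We answer it in the negative in every dimension at least three.

Let us fix the terminology. Manifolds are connected, metrics are $C^\infty$, and curvature means sectional curvature. A manifold is \emph{hyperbolic} if its curvature is $-1$. A \emph{critical point} of a map between manifolds of the same dimension is a point where the differential is not invertible.

\begin{thm}
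\label{thm:main}
For each $n\ge3$ there is $R>0$ with the following property. Let $(M,g)$ be a closed hyperbolic $n$-manifold whose injectivity radius at a point $o$ exceeds $R$. Then there exist a negatively curved metric $h$ on $M$ and a harmonic homeomorphism $u\colon(M,g)\to(M,h)$, homotopic to the identity, whose set of critical points is $\{o\}$. The map $u$ is the $C^\infty$ limit of a one-parameter family of diffeomorphisms.
\end{thm}

By residual finiteness, every closed hyperbolic manifold has a finite cover that satisfies the hypothesis.

One might still hope that the existence of a harmonic homeomorphism forces the two manifolds to be diffeomorphic. This is also false. Recall that a homotopy $n$-sphere $\Sigma$ belongs to the \emph{Gromoll group} $\Gamma^n_k$~\cite{Gromoll} if it is obtained by gluing two discs along a compactly supported diffeomorphism of $\R^{n-1}\subset S^{n-1}$ that preserves the first $k-1$ coordinates.

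\begin{thm}
\label{thm:exotic}
Let $n\ge7$ and $\Sigma\in\Gamma^n_k$, where
\begin{equation}
\label{eq:depth}
1\le n-k\le\tfrac12(k-1)(k-2).
\end{equation}
For each $\varepsilon>0$ there is $R>0$ with the following property. Let $M$ be a closed hyperbolic $n$-manifold whose injectivity radius at some point exceeds $R$. Then there exist a metric $g$ on $M$ with curvature in $(-1-\varepsilon,-1+\varepsilon)$, a negatively curved metric $h$ on $M\#\Sigma$, and a harmonic homeomorphism $(M,g)\to(M\#\Sigma,h)$ with exactly one critical point.
\end{thm}

\begin{cor}
\label{cor:exotic}
If $n\ge17$ and $n\equiv1,2,3$ or $7\pmod 8$, then there is a harmonic homeomorphism between two closed negatively curved $n$-manifolds that are not diffeomorphic.
\end{cor}

In the corollary, ``not diffeomorphic'' cannot be strengthened to ``not PL homeomorphic'', by the Hauptvermutung for smooth homeomorphisms~\cite{SS}. Condition \eqref{eq:depth} is used only to make a linear system elliptic, and we do not know whether it can be dropped. Our construction gives no control on the pinching of the target metric.

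We recall the earlier work. Lawson and Yau conjectured that a harmonic homotopy equivalence between closed negatively curved manifolds is a diffeomorphism. Farrell and Jones~\cite{FJ} disproved this by putting negatively curved metrics on manifolds $M\#\Sigma$, by an argument that does not tell whether the harmonic map is injective. Farrell, Ontaneda, and Raghunathan~\cite{FOR} found noninjective harmonic maps homotopic to diffeomorphisms for $n\ge6$. The result closest to ours is that of Farrell and Ontaneda~\cite{FO}. For $n>10$ they obtained, between almost hyperbolic manifolds, a harmonic map that is a limit of diffeomorphisms without being one, and they left open whether it is injective. Between Euclidean spaces, harmonic homeomorphisms with critical points go back to Wood~\cite{Wood}, whose example we perturb in Lemma~\ref{lem:Wood}. See Kalaj and Zhu~\cite{KZ} for a recent positive result on quasiregular maps in $\R^3$.

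In contrast with \cite{FJ,FO,FOR}, which rely on topological obstructions, we must know the harmonic map well enough to see that it is injective. For this we use the scheme by which Akutagawa and Matsumoto~\cite{AM}, following Li and Tam~\cite{LT}, solved the Dirichlet problem between asymptotically hyperbolic manifolds. One constructs an approximate solution whose tension field tends to zero at infinity, bounds its distance from a harmonic map by a comparison inequality on the universal cover, and passes to derivatives by interpolation. Two further ingredients are needed here. The first is a harmonic germ whose singularity changes the smooth structure (Lemma~\ref{lem:exotic}). The second is an extension theorem (Proposition~\ref{prop:extension}), which continues such a germ to a harmonic homeomorphism onto a negatively curved manifold that is asymptotically hyperbolic up to scale. Both treat a metric as the unknown in the harmonic map equation. Without curvature restrictions, that point of view appears in the work of Eells and Ferreira~\cite{EF}.

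\section{Approximate solution}
\label{sec:approximate}

Throughout, $n=m+1\ge3$. Let $(\HH^n,g_0)$ be the hyperbolic space with a base point $o$, and let $\Omega$ be the open shell between the spheres of radii $1$ and $2$ about $o$. We fix a smooth nondecreasing function $\chi$ that is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$.

A \emph{model} consists of a metric $g$ on $\HH^n$, equal to $g_0$ outside a compact set, and a smooth homeomorphism $u_0$ from a neighborhood of $o$ onto an open subset of $\HH^n$, subject to the following conditions.
\begin{enumerate}
\item[(M1)] The map $u_0$ is harmonic from $g$ to $g_0$. Its set of critical points is $\{o\}$, and $du_0$ has rank at least two at $o$.
\item[(M2)] For some closed geodesic ball $B$ centered at $u_0(o)$ and contained in the image, $D=u_0^{-1}(B)$ is a smoothly embedded closed ball inside the open unit ball about $o$.
\item[(M3)] Every Killing field of $(\Omega,g)$ extends to a Killing field of $(\HH^n,g)$.
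\end{enumerate}
If a manifold $M$ contains a neighborhood of $D$, we write $M[u_0]$ for the smooth manifold obtained by gluing the interior of $B$ to $M\setminus\{o\}$ along $u_0$. It has the same underlying space as $M$. The identity $M\to M[u_0]$ is a smooth homeomorphism, given near $o$ by $u_0$.

We begin by constructing models.

\begin{lem}
\label{lem:CK}
Let $F\colon\R^k\to\R^n$ be a polynomial map with harmonic components and $F(0)=0$. Equip both spaces with the metric of curvature $-\lambda^2$, written in normal coordinates. Then there is a harmonic germ $F_\lambda$ at the origin that has the same $2$-jet as $F$, and whose $3$-jet converges to that of $F$ as $\lambda\to0$.
\end{lem}

\begin{proof}
Apply the Cauchy--Kovalevskaya theorem with the Cauchy data of $F$ on a coordinate hyperplane. The Taylor coefficients of the solution depend continuously on $\lambda$, and $F_0=F$. The one second derivative at the origin that is not prescribed by the data is determined by the equation at the origin, which is the Euclidean one.
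\end{proof}

\begin{lem}
\label{lem:Wood}
There is a model with $g=g_0$ for which $u_0$ is the $C^\infty$ limit of a one-parameter family of diffeomorphisms that agree with $u_0$ outside a compact subset of the interior of $D$.
\end{lem}

\begin{proof}
In coordinates $(x,t)=(x,t_1,\dots,t_m)$, the map
\begin{equation*}
F(x,t)=\bigl(t_1t_2+\tfrac13x^3+x\abs{t}^2-nxt_2^2,\ t_1-nxt_2,\ t_2,\ \dots,\ t_m\bigr)
\end{equation*}
has harmonic components, and its Jacobian determinant is $x^2+\abs{t}^2+2nxt_1t_2$. For small $\lambda>0$, the Jacobian of $F_\lambda$ therefore vanishes at the origin together with its gradient and has positive definite Hessian there. After rescaling both metrics, $F_\lambda$ is a harmonic germ $u_0$ from $\HH^n$ to itself.

Use $x$ and the last $m$ components of $u_0$ as new coordinates in the domain. Then $u_0(x,t)=(f(x,t),t)$, where $\partial_xf>0$ except at the origin. Hence $u_0$ is injective near the origin and (M1) holds. Take $B$ small, and let $\zeta$ be a cutoff function supported in the interior of $D$ and equal to $1$ near the origin. For small $\epsilon>0$ we have $\partial_x(f+\epsilon x\zeta)>0$, so $(f+\epsilon x\zeta,t)$ is a diffeomorphism. It maps $D$ onto $B$, which proves (M2). Condition (M3) holds because $g=g_0$ and $\Omega$ is connected.
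\end{proof}

\begin{lem}
\label{lem:exotic}
Let $\Sigma$ and $\varepsilon$ be as in Theorem~\ref{thm:exotic}. There is a model for which $g$ has curvature in $(-1-\varepsilon,-1+\varepsilon)$ and $M[u_0]$ is diffeomorphic to $M\#\Sigma$.
\end{lem}

\begin{proof}
We define the map first and the metric afterwards. Put $l=n-k$, and write points of $\R^n$ either as $(t,x)\in\R^k\times\R^l$ or as $(t_1,z)\in\R\times\R^{n-1}$. Let $\psi$ be a diffeomorphism of $\R^{n-1}$ that exhibits $\Sigma$ as an element of $\Gamma_k^n$. As in Alexander's trick, set
\begin{equation*}
\alpha(t_1,z)=
\begin{cases}
(t_1,t_1\psi(z/t_1))&\text{if $t_1>0$},\\
(t_1,z)&\text{if $t_1\le0$}.
\end{cases}
\end{equation*}
Set also $\beta(t,x)=(t,\mu x)$, where $\mu=\exp(-1/(\abs t^2+\abs x^2))$. Both maps are homeomorphisms that preserve $t$ and are diffeomorphisms away from the origin. Since $\alpha$ is positively homogeneous of degree one,
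\begin{equation*}
u_0(t,x):=\beta(\alpha(t,x))=(t,f(t,x)),
\end{equation*}
where $f$ is smooth and flat at the origin, that is, all its derivatives vanish there.

To identify $M[u_0]$, take a small smooth convex body $D_1$ around the origin whose boundary contains a neighborhood of $\{\delta\}\times\delta\supp\psi$ in a hyperplane $\{t_1=\delta\}$. Then $\alpha$ preserves $D_1$, and it acts on $\partial D_1$ as a rescaled copy of $\psi$ extended by the identity. Adding a small radial bump function to $\mu$ turns $\beta$ into a diffeomorphism without changing it near $\partial D_1$ or outside $D_1$. So $M[u_0]$ is obtained by cutting out $D_1$ and regluing it along $\psi$. With the appropriate orientation, this is $M\#\Sigma$.

We next choose coordinates in the two hyperbolic spaces. The traceless quadratic forms on $\R^k$ form a space of dimension $k(k+1)/2-1$. Those that are products of two real linear forms make up a semialgebraic cone of dimension $2k-2$. By \eqref{eq:depth}, a generic $l$-dimensional subspace meets this cone only at $0$. Let $Q^1,\dots,Q^l$ be a basis of such a subspace. Lemma~\ref{lem:CK} gives a harmonic germ $\iota\colon\HH^k\to\HH^n$ with $2$-jet $(t,Q^1(t),\dots,Q^l(t))$. Change the target coordinates by a map tangent to the identity so that $\iota(t)=(t,0)$. In the domain, use coordinates in which
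\begin{equation*}
g_0=\cosh^2\abs x\;g_{\HH^k}(t)+g_{\HH^l}(x).
\end{equation*}
The map $(t,x)\mapsto(t,0)$ has tension field $\tau(\iota)/\cosh^2\abs x=0$. Hence the tension field of $u_0$ with respect to $g_0$ is flat at the origin.

Since $n\ne2$, the assignment $g\mapsto\sigma^{ij}=g^{ij}\sqrt{\det g}$ is a bijection from metrics to positive definite matrix functions. In terms of $\sigma$ the tension field is linear:
\begin{equation*}
\sqrt{\det g}\,\tau(u_0)=\mathcal L\sigma:=(\partial_i\sigma^{ij})\,\partial_ju_0+\sigma^{ij}\,\nabla_i\partial_ju_0,
\end{equation*}
where $\nabla$ is the pulled-back connection. Let $\sigma_0$ correspond to $g_0$. In the frame $\partial_1u_0,\dots,\partial_ku_0$, $\partial/\partial x^1,\dots,\partial/\partial x^l$, write
\begin{equation*}
\nabla_i\partial_ju_0=\sum_{s\le k}A^s_{ij}\,\partial_su_0+\sum_pB^p_{ij}\frac{\partial}{\partial x^p},\qquad
-\mathcal L\sigma_0=\sum_{s\le k}a^s\,\partial_su_0+\sum_pb^p\frac{\partial}{\partial x^p},
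\end{equation*}
and put $A^s=0$ and $a^s=0$ for $s>k$. The functions $a^s$ and $b^p$ are flat, and $B^p(0)$ is the Hessian of $Q^p$. We have $\mathcal L(\sigma_0+\sigma)=0$ as soon as
\begin{equation}
\label{eq:sigma}
\sigma^{ij}B^p_{ij}=b^p\quad(1\le p\le l),\qquad
\partial_i\sigma^{is}+\sigma^{ij}A^s_{ij}=a^s\quad(1\le s\le n).
\end{equation}

The $B^p$ are independent near the origin, so the first group of equations has a flat solution. After subtracting it, we are left with an equation $\mathcal P\sigma=\tilde a$ with $\tilde a$ flat. Here $\sigma$ is a section of the bundle $E$ of symmetric matrices orthogonal to all $B^p$, and $\mathcal P$ is the operator in the second group. Its symbol at a covector $\xi\ne0$ is $\sigma\mapsto\sigma\xi$. If $\eta$ annihilates the image of the symbol at the origin, then the product $\xi\eta$ lies in the span of the $Q^p$, so $\eta=0$. Thus the symbol is surjective and $\mathcal P\mathcal P^*$ is strongly elliptic near the origin.

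Consider the Dirichlet problem $\mathcal P\mathcal P^*V=\tilde a$, $V|_{\partial}=0$, on the coordinate ball of radius $\delta$. After dilation to the unit ball, the operator converges smoothly as $\delta\to0$ to a homogeneous strongly elliptic operator with constant coefficients, which is coercive on $H_0^1$. For small $\delta$ the problem therefore has a smooth solution, with uniform Sobolev estimates in the dilated variables. As $\tilde a$ is flat, $\mathcal P^*V$ yields a solution $\sigma$ of \eqref{eq:sigma} each of whose $C^j$ norms is $O(\delta^N)$ for every $N$. Cut it off outside the ball of radius $\delta/2$ and add it to $\sigma_0$. The resulting metric $g$ is as close to $g_0$ in $C^2$ as we wish, and (M1) holds near $o$. For small $B$, the set $D$ is a smooth compact domain homeomorphic to a ball, so (M2) follows from the $h$-cobordism theorem.

To arrange (M3), choose points $p_0,\dots,p_n\in\Omega$ that do not lie in a totally geodesic hypersurface. On disjoint balls of radius $\delta'$ about them, contained in $\Omega$, multiply $g$ by $1+\epsilon\exp(-1/(\delta'^2-d(p_i,\cdot)^2))$ with $\epsilon>0$ small. Just inside each boundary sphere the scalar curvature differs from $-n(n-1)$, so a Killing field of $(\Omega,g)$ is tangent to these spheres. Outside the balls it is the restriction of a Killing field of $g_0$. That field must vanish at every $p_i$, and hence identically. So $(\Omega,g)$ has no nonzero Killing field.
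\end{proof}

From now on a model $(g,u_0)$ is fixed, and norms and derivatives refer to $g$ unless stated otherwise. For a symmetric $2$-tensor $h$ put
\begin{equation*}
S(h)=\tfrac12(\tr_gh)g-h.
\end{equation*}
The linear map $S$ is invertible because $n\ne2$. We call $h$ \emph{conserved} if $\dv S(h)=0$, and we say that a tensor \emph{decays} if it tends to zero at infinity together with all its covariant derivatives. The identity
\begin{equation}
\label{eq:BE}
\dv S(u^*h)=-h(\tau(u),du)
\end{equation}
of Baird and Eells~\cite{BE} shows that a local diffeomorphism $u$ is harmonic if and only if $u^*h$ is conserved. Our task is thus to extend $h_0=u_0^*g_0$ from $D$ to a conserved metric of negative curvature outside $D$.

By (M2) and the disc theorem, there is a smooth function $r$ without critical points near the closure of $\HH^n\setminus D$ that vanishes on $\partial D$, is positive outside $D$, and equals the $g_0$-distance from $o$ outside a ball of radius $r_1$. We take $r_1>2$ so large that $g=g_0$ on $\{r\ge r_1\}$. Put
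\begin{equation*}
\nu=dr/\abs{dr},\qquad\gamma=g-\nu\otimes\nu,\qquad h_1=\gamma+m\,\nu\otimes\nu.
\end{equation*}
Then $S(h_1)=(m-1)\gamma$, so $\dv S(ah_1)=a\dv S(h_1)$ for every function $a=a(r)$. On $\{r\ge r_1\}$ the tensor
\begin{equation}
\label{eq:hab}
h_{a,b}=(ma-(m-2)b)\,dr^2+(a+b)\gamma
\end{equation}
satisfies $S(h_{a,b})=(m-1)(a\gamma+b\,dr^2)$. It is conserved precisely when
\begin{equation}
\label{eq:b}
b'=m(a-b)\coth r.
\end{equation}

\begin{lem}
\label{lem:causal}
\begin{enumerate}
\item[(i)] The tensor $h_0$ extends from a neighborhood of $D$ to a conserved decaying tensor on $\HH^n$, not necessarily positive, which we again call $h_0$.
\item[(ii)] Let $a(r)$ be smooth, nondecreasing, and zero for $r\le0$. There is a smooth tensor $J$, vanishing on $D$, such that $ah_1+J$ is conserved and
\begin{equation}
\label{eq:J}
\abs J\le C\int_0^ra,\qquad\abs{\nabla J}\le Ca,\qquad\abs{\nabla^2J}\le C(a+a').
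\end{equation}
For $r\le r_1$ the first bound also holds for the first two derivatives of $J$ along the level sets of $r$. The constant $C$ does not depend on $a$. Moreover $ah_1+J-h_{a,b}$ decays, where $b$ solves \eqref{eq:b} with $b(r_1)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Given a smooth $1$-form $\omega$ vanishing on $D$, we solve $\dv T=\omega$ outward from $D$. On $\{r\le r_1+1\}$ we take $T=\theta g+\nu\otimes\eta+\eta\otimes\nu$, where $\theta$ is a function and $\eta$ is a $1$-form orthogonal to $\nu$. Up to terms of order zero in $(\theta,\eta)$, the normal and tangential parts of $\dv T$ are
\begin{equation*}
\partial_\nu\theta+\dv_\gamma\eta\qquad\text{and}\qquad\nabla_\nu\eta+d_\gamma\theta,
\end{equation*}
where the subscript $\gamma$ indicates operators on the level sets. This is a linear symmetric hyperbolic system with time $r$ on compact level sets. It has a smooth solution that vanishes on $D$, and each Sobolev norm of the solution on a level set is bounded by a constant times the integral in $r$ of the same norm of $\omega$.

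On $\{r\ge r_1\}$ we use instead $T=\theta\,dr^2+dr\otimes\eta+\eta\otimes dr+T_0$. Here $T_0$ is prescribed: it is the tangential part of the solution just found, multiplied by $1-\chi(r-r_1)$. In polar coordinates the equations read
\begin{align*}
\partial_r\eta+m\eta\coth r&=\omega^{\mathrm{tan}}-\dv_\gamma T_0,\\
\partial_r\theta+m\theta\coth r&=\omega(\partial_r)-\dv_\gamma\eta+(\tr_\gamma T_0)\coth r.
\end{align*}
They are solved by two successive integrations, and the solution continues the previous one smoothly across $r=r_1$. If $\omega=0$ for $r\ge r_1+1$, then $T$ and all its covariant derivatives are $O(e^{-mr})$, with constants controlled by the data at $r=r_1+1$.

For (i), take a cutoff function $\zeta$ equal to $1$ near $D$, solve with $\omega=-\dv S(\zeta h_0)$, and use $\zeta h_0+S^{-1}T$.

For (ii), solve with $\omega=-a\dv S(h_1)$ and put $J=S^{-1}T$. On $\{r\le r_1+1\}$, all tangential derivatives of $T$ are $O(\int_0^ra)$. The equations then bound the derivatives in $r$, and since $\int_0^ra\le Ca$ there, we get \eqref{eq:J}. For $r\ge r_1+1$, the tensor $T-(m-1)b\,dr^2$ solves the homogeneous system with data of size $O(\int_0^{r_1+1}a)$. Finally, \eqref{eq:b} gives $0\le b\le a$, $b\le C\int_0^ra$, $\abs{b'}\le Ca$, and $\abs{b''}\le C(a+a')$.
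\end{proof}

The next step is to choose $a$ so that the curvature is negative. The strict convexity of $B$ is what allows the process to start.

\begin{lem}
\label{lem:growth}
The function $a=e^{2\varphi}-1$ can be chosen so that $h=h_0+ah_1+J$ is a negatively curved metric on $\{r\ge0\}$ and the following holds as $r\to\infty$: $\varphi/r\to\infty$, the derivatives $\varphi'$ and $\varphi''$ grow at most exponentially, and $e^{2\varphi}K_h\to-\infty$ uniformly over all planes.
\end{lem}

\begin{proof}
Let $\Lambda$, $\Lambda'$, $L$ be large constants, to be fixed in this order. Set $\varphi=\Phi(s(r))$, where
\begin{equation*}
\Phi'=\exp(-\Lambda e^{-2\Phi}),\quad\Phi(0)=0,\qquad s(r)=L\exp(\Lambda'r-1/r)\quad(r>0),
\end{equation*}
and $s=0$ for $r\le0$. Write $w=e^{2\varphi}=1+a$. Then $e^{-\Lambda}s'\le\varphi'\le s'$ and
\begin{equation}
\label{eq:phi}
\varphi''=\frac{2\Lambda}{w}\varphi'^2+\frac{s''}{s'}\varphi',\qquad
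\frac{s''}{s'}\ge\Lambda'-1+(1/r-1)^2.
\end{equation}
The assertions about the growth of $\varphi$ follow.

The function $\mathsf a=e^{2\Phi}-1$ is convex, vanishes at $0$, and satisfies $\mathsf a'\ge2e^{-\Lambda}\mathsf a$. Splitting the integral at $s/2$, we get
\begin{equation*}
s\int_0^s\frac{\mathsf a(\sigma)}{\sigma}\,d\sigma\le s\,\mathsf a(s/2)+2\int_{s/2}^s\mathsf a\le C_\Lambda\mathsf a(s).
\end{equation*}
Since $s/s'=(\Lambda'+r^{-2})^{-1}$ increases with $r$, a change of variables gives
\begin{equation}
\label{eq:integral}
\frac1w\int_0^ra\le\frac{s}{ws'}\int_0^s\frac{\mathsf a(\sigma)}{\sigma}\,d\sigma\le\frac{C_\Lambda}{s'}\le\frac{C_\Lambda}{\varphi'}.
\end{equation}
The left-hand side is also at most $r$, so it tends to zero uniformly as $L\to\infty$. Consider
\begin{equation*}
\hat h=h/w=w^{-1}h_0+(1-w^{-1})h_1+J/w.
\end{equation*}
Near $\partial D$ the tensor $h_0$ is positive, and away from $\partial D$ we have $w\to\infty$ as $L\to\infty$. So for large $L$, the tensor $\hat h$ is a metric uniformly equivalent to $g$. The constants of this equivalence, and the constants $c$, $C$, $\delta$ below, do not depend on $\Lambda$, $\Lambda'$, $L$.

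By \eqref{eq:J},
\begin{equation*}
w^{-1}\nabla h=2\varphi'\,dr\otimes h_1+O(1),\qquad
w^{-1}\nabla^2h=(2\varphi''+4\varphi'^2)\,dr\otimes dr\otimes h_1+O(1+\varphi').
\end{equation*}
Let $\Pi$ be a tangent plane, and choose an $\hat h$-orthonormal basis $X$, $Y$ of $\Pi$ with $dr(Y)=0$. Curvature is affine in the second derivatives of a metric and quadratic in the first. Therefore
\begin{equation}
\label{eq:K}
wK_h(\Pi)=-\varphi''\,dr(X)^2\,h_1(Y,Y)+\varphi'^2G+O(1+\varphi').
\end{equation}
Here $G$ is the curvature of $\Pi$ at the origin for the metric $\hat h+(e^{2\ell}-1)h_1$ on the tangent space, where $\ell$ is the linear function $dr$ and the tensors $\hat h$, $h_1$ are constant. It is a smooth function of the data $(\hat h,h_1,dr,\Pi)$, which range over a compact set.

If $\Pi\subset\ker dr$, the Gauss equation gives $G=-\abs{dr}^2_{\hat h}\det_{\hat h}(h_1|_\Pi)<0$. If $\hat h=h_1$, the formula for a conformal change gives $G=dr(X)^2-\abs{dr}^2_{h_1}\le0$. Hence, by continuity and \eqref{eq:integral}, there is $\delta>0$ such that
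\begin{equation*}
G\le-c\quad\text{if $\abs{dr(X)}\le\delta$},\qquad
G\le C\abs{\hat h-h_1}\le\frac Cw+\frac{CC_\Lambda}{\varphi'}\quad\text{in all cases}.
\end{equation*}
Since $\varphi''\ge0$, we can fix $\Theta\ge1$ so that $wK_h(\Pi)\le-\varphi'$ whenever $\varphi'\ge\Theta$ and $\abs{dr(X)}\le\delta$. If $\varphi'\ge\Theta$ and $\abs{dr(X)}\ge\delta$, then \eqref{eq:phi} and \eqref{eq:K} give
\begin{equation*}
wK_h(\Pi)\le(C-2c\delta^2\Lambda)\frac{\varphi'^2}{w}+\bigl(CC_\Lambda+C-c\delta^2(\Lambda'-1)\bigr)\varphi'.
\end{equation*}
We fix $\Lambda$ and then $\Lambda'$ so that this is at most $-\varphi'$. This settles the region $\{\varphi'\ge\Theta\}$, including the behavior at infinity.

It remains to show that $K_h<0$ on $\{\varphi'\le\Theta\}$ for large $L$. Otherwise there is a sequence $L\to\infty$ with planes $\Pi$ in this region for which $K_h(\Pi)\ge0$. As $s'$ is bounded at their base points, $r$, $s$, and $a$ tend to $0$ there. Passing to a subsequence, we may assume that $\Pi\to\Pi_\infty$, a plane at a point of $\partial D$, and that $\varphi'\to\lambda\ge0$. At the base points,
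\begin{equation*}
h\to h_0,\qquad\nabla h\to\nabla h_0+2\lambda\,dr\otimes h_1.
\end{equation*}
Also $\nabla^2h$ is bounded except for the term $a''\,dr\otimes dr\otimes h_1$. The contribution of that term to the curvature is nonpositive, and it is zero on planes contained in $\ker dr$.

If $\lambda=0$, then by \eqref{eq:J} the rest of the $2$-jet of $h$ converges to that of $h_0$. So $\limsup K_h(\Pi)\le-1$, a contradiction.

If $\lambda>0$, then $\varphi''\to\infty$ by \eqref{eq:phi}, and \eqref{eq:K} forces $\Pi_\infty$ to be tangent to $\partial D$. Choose planes $\Pi'\subset\ker dr$ at the same points with $\Pi'\to\Pi_\infty$. By what was said about $\nabla^2h$, we have $K_h(\Pi)\le K_h(\Pi')+o(1)$. By Lemma~\ref{lem:causal}, the metrics induced by $h$ on the level sets converge in $C^2$ to the one induced by $h_0$ on $\partial D$. Their second fundamental forms converge to
\begin{equation*}
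\mathrm{II}_0+\lambda\abs{dr}_{h_0}h_1|_{T\partial D},
\end{equation*}
where $\mathrm{II}_0$ is the second fundamental form of $\partial D$ for $h_0$. This form is positive definite, because $u_0(D)$ is a geodesic ball. The Gauss equation now yields $\limsup K_h(\Pi')\le K_{h_0}(\Pi_\infty)=-1$, again a contradiction.
\end{proof}

We now slow the growth down so that the end becomes asymptotically hyperbolic.

\begin{prop}
\label{prop:extension}
There are a smooth conserved tensor $h$ on $\HH^n$ and a constant $A_\infty>0$ such that $h=u_0^*g_0$ on $D$, $h$ is a negatively curved metric on $\HH^n\setminus\{o\}$, and $h-A_\infty g$ decays.
\end{prop}

\begin{proof}
Start from the metric of Lemma~\ref{lem:growth}. For $r\ge r_1$ it equals $h_{a,b}+Z$, where $Z$ is conserved and decays. We keep $Z$ and alter $a$ and $b$ for large $r$. Put
\begin{equation*}
A=a+b,\qquad y=\frac{a-b}{a+b}\in[0,1],\qquad W=\sqrt{1+(m-1)y},\qquad P=\frac{(\sqrt A\sinh r)'}{\sqrt A\,W}.
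\end{equation*}
Then $h_{a,b}=A(W^2dr^2+\gamma)$. The definition of $P$ and equation \eqref{eq:b} are together equivalent to
\begin{equation}
\label{eq:ODE}
(\log A)'=2(pW-1)\coth r,\qquad y'=(1-y)(\log A)'-2my\coth r,
\end{equation}
where $p=P/\cosh r$. With $z=P'/\sinh r$, the curvatures of the warped product $h_{a,b}$ lie between
\begin{equation}
\label{eq:warped}
-\frac{z}{AW}\qquad\text{and}\qquad-\frac{P^2-1}{A\sinh^2r}.
\end{equation}
By \eqref{eq:ODE}, $A^{-1}\nabla h_{a,b}=O(1+p)$ and $A^{-1}\nabla^2h_{a,b}=O(1+p^2+\abs z)$. As $Z$ is bounded in $C^2$, it follows for large $A$ that
\begin{equation}
\label{eq:error}
A\,\abs{K_{h_{a,b}+Z}-K_{h_{a,b}}}\le C(1+p^2+\abs z)/A.
\end{equation}
The constant is the same for all solutions of \eqref{eq:ODE} with $0\le y\le1$.

For the functions given by Lemma~\ref{lem:growth}, $P$ is positive, $p$ and $z$ grow at most exponentially, and $A$ grows faster than any exponential. So the right-hand side of \eqref{eq:error} tends to zero and $AK_{h_{a,b}}\to-\infty$. By \eqref{eq:warped}, $z\ge1$ and $p\ge1$ for all large $r$.

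Take $r_2$ large. On $[r_2,\infty)$ replace $z$ by
\begin{equation*}
(1-\chi(r-r_2))z+\chi(r-r_2),
\end{equation*}
and redefine $P$, $A$, $y$ by $P'=z\sinh r$ and \eqref{eq:ODE}, keeping their values at $r_2$. The new $h_{a,b}$ is conserved and continues the old one smoothly. We still have $z\ge1$ and $p\ge1$. Hence $y$ stays in $[0,1]$, $A$ is nondecreasing, the solution exists for all $r$, and $AK_{h_{a,b}}\le-1/\sqrt m$.

For $r\ge r_2+1$ the difference $P-\cosh r$ is a nonnegative constant. So the new $p$ and $z$ are bounded by the maxima of the old ones on $[r_2,r_2+1]$. The right-hand side of \eqref{eq:error} is therefore at most $Ce^{Cr_2}/A(r_2)$ on $[r_2,\infty)$. For large $r_2$ this is less than $1/\sqrt m$, and $h=h_{a,b}+Z$ is negatively curved.

Finally, $p-1=O(e^{-r})$ and $W\le1+(m-1)y/2$. Thus \eqref{eq:ODE} gives
\begin{equation*}
y'\le-(m+1)y+O(e^{-r}).
\end{equation*}
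It follows that $y$ and $(\log A)'$ are $O(e^{-r})$, and differentiating \eqref{eq:ODE} shows the same for all their derivatives. So $A$ has a finite limit $A_\infty$, and $h-A_\infty g$ decays.
\end{proof}

Truncating this solution gives approximate harmonic maps between closed manifolds. Let $R>r_1$, and let $M$ be a closed hyperbolic manifold whose injectivity radius at $o$ exceeds $R+2$. We identify the ball of radius $R+2$ about $o$ with the one in $\HH^n$, and denote again by $g$ the metric on $M$ that is the model metric on this ball and hyperbolic elsewhere. Let $N=M[u_0]$, and let $v\colon M\to N$ be the identity of the underlying spaces.

\begin{prop}
\label{prop:approximate}
For large $R$ there is a metric $h_R$ on $N$ with the following properties, where all constants and convergences are uniform in $M$ and the constants do not depend on $R$.
\begin{enumerate}
\item[(i)] The curvature of $h_R$ is at most $-\kappa^2<0$.
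\item[(ii)] On the ball of radius $R$, $v^*h_R$ is the tensor $h$ of Proposition~\ref{prop:extension}. On all of $M$, the tensor $v^*h_R$ and each of its derivatives are bounded.
\item[(iii)] For some $c>0$, at least two singular values of $dv$ are $\ge c$ at every point, and outside $D$ all of them are.
\item[(iv)] $\tau(v)=0$ on the ball of radius $R$, and $\sup_M\abs{\tau(v)}\to0$ as $R\to\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
On $N\setminus\{o\}=M\setminus\{o\}$ let $h_R$ be $(1-\chi(r-R))h+\chi(r-R)A_\infty g$. It equals $u_0^*g_0$ on $D$, so it extends to a smooth metric on $N$. Since $h-A_\infty g$ decays, the assertions follow from Proposition~\ref{prop:extension}, (M1), and \eqref{eq:BE}.
\end{proof}

\section{Existence}
\label{sec:existence}

We keep the notation of Proposition~\ref{prop:approximate}. By the theorem of Eells and Sampson~\cite{ES}, there is a harmonic map $u_1\colon(M,g)\to(N,h_R)$ homotopic to $v$. We compare it with $v$ by the argument of \cite[Section 2]{AM}.

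\begin{lem}
\label{lem:distance}
We can write $u_1=\exp_v\xi$, where $\xi$ is a vector field along $v$ each of whose $C^j$ norms tends to zero as $R\to\infty$, uniformly in $M$.
\end{lem}

\begin{proof}
Lift a homotopy to obtain maps $\tilde u_1$, $\tilde v$ between the universal covers. As in~\cite{SY2}, the function $\tilde d=d(\tilde u_1,\tilde v)$ descends to $M$, and so does $\xi=\exp_{\tilde v}^{-1}\tilde u_1$. In a Hadamard manifold of curvature at most $-\kappa^2$, the distance function satisfies
\begin{equation*}
\nabla^2d(V,V)\ge\kappa\tanh(\kappa d/2)\bigl(\abs{V_1^\perp}^2+\abs{V_2^\perp}^2\bigr),\qquad V=(V_1,V_2),
\end{equation*}
off the diagonal, where $\perp$ denotes the part normal to the connecting geodesic (see \cite{JK} and \cite[Section 2]{AM}). By Proposition~\ref{prop:approximate}(iii), the part of $dv$ normal to any one direction has norm at least $c$. Hence, where $\tilde d>0$,
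\begin{equation*}
\Delta_g\tilde d\ge c^2\kappa\tanh(\kappa\tilde d/2)-\abs{\tau(v)}.
\end{equation*}
Evaluating at a maximum point and using Proposition~\ref{prop:approximate}(iv), we find that $\sup\abs\xi=\sup\tilde d\to0$.

The universal covers have uniformly bounded geometry, and the derivatives of $\tilde v$ are uniformly bounded. In particular $\tilde u_1$ maps unit balls into balls of bounded radius. Cheng's gradient estimate~\cite{Cheng} bounds $d\tilde u_1$, and interior elliptic estimates then bound all higher derivatives. So $\xi$ is bounded in every $C^j$ norm, and the lemma follows by interpolation.
\end{proof}

Near the critical point, a small perturbation of $v$ need not be injective. We therefore restore $v$ there and compensate by changing the target metric over $\Omega$. We use the following case of a theorem of Delay~\cite{Delay}. On a relatively compact connected smooth domain $\Omega$ in a Riemannian manifold, let $\omega$ be a smooth compactly supported $1$-form that is $L^2$-orthogonal to all Killing fields of $\Omega$. Then $\omega$ is the divergence of a smooth symmetric $2$-tensor on the manifold with support in $\overline\Omega$.

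\begin{lem}
\label{lem:correction}
Let $\mathcal K\subset\Omega$ be compact. Let $\omega_i$ be smooth $1$-forms supported in $\mathcal K$ that are orthogonal to the Killing fields of $(\Omega,g)$ and tend to zero in $C^\infty$. Then there are smooth symmetric tensors $E_i$, supported in $\overline\Omega$ and tending to zero in $C^\infty$, with $\dv S(E_i)=\omega_i$.
\end{lem}

\begin{proof}
The smooth symmetric tensors $E$ with $\supp E\subset\overline\Omega$ and $\supp\dv S(E)\subset\mathcal K$ form a Fr\'echet space. By (M3) and Delay's theorem, $E\mapsto\dv S(E)$ maps it onto the Fr\'echet space of $1$-forms supported in $\mathcal K$ and orthogonal to the Killing fields. By the open mapping theorem, null sequences lift to null sequences.
\end{proof}

\begin{prop}
\label{prop:exact}
If $R$ is large enough, depending only on the model, then there are a negatively curved metric $h'$ on $N$ and a harmonic homeomorphism $u\colon(M,g)\to(N,h')$ that equals $v$ on $D$ and whose set of critical points is $\{o\}$.
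\end{prop}

\begin{proof}
Fix a smooth radial function $\zeta$ that is $0$ near the closed unit ball about $o$ and $1$ near the complement of the open ball of radius $2$. Put $u=\exp_v(\zeta\xi)$. On the unit ball $u=v$. Outside it, $u$ is a local diffeomorphism for large $R$, by Lemma~\ref{lem:distance} and Proposition~\ref{prop:approximate}(iii). Thus $u$ is a local homeomorphism between closed manifolds, and so a covering map. As it is homotopic to the homeomorphism $v$, it is a homeomorphism.

Let $\omega=\dv S(u^*h_R)$. By \eqref{eq:BE}, it is supported in a fixed compact subset of $\Omega$. By Lemma~\ref{lem:distance}, it tends to zero in $C^\infty$ as $R\to\infty$, uniformly in $M$. Since $u_1$ is harmonic,
\begin{equation*}
\omega=\dv S(u^*h_R-u_1^*h_R),
\end{equation*}
and the tensor on the right is compactly supported in the ball of radius $2$. By (M3) and integration by parts, $\omega$ is orthogonal to every Killing field of $(\Omega,g)$.

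Lemma~\ref{lem:correction} now gives a tensor $E$ supported in $\overline\Omega$, as small as we wish in $C^2$ when $R$ is large, for which $u^*h_R+E$ is conserved. Because $u$ is a diffeomorphism away from $o$, we can set $h'=h_R+(u^{-1})^*E$. For large $R$ this is a negatively curved metric by Proposition~\ref{prop:approximate}. By \eqref{eq:BE}, the tension field of $u\colon(M,g)\to(N,h')$ vanishes away from $o$, and hence everywhere.
\end{proof}

The results stated in the introduction now follow.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:exact} to the model of Lemma~\ref{lem:Wood}, for which $g$ is the given hyperbolic metric. Replacing $u|_D=u_0$ by the diffeomorphisms of that lemma gives a one-parameter family of diffeomorphisms $M\to N$ that converges to $u$ in $C^\infty$. Use one of them to identify $N$ with $M$. Then $u$ is homotopic to the identity and has all the required properties.
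\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exotic}]
Apply Proposition~\ref{prop:exact} to the model of Lemma~\ref{lem:exotic}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exotic}]
Antonelli, Burghelea, and Kahn~\cite{ABK} proved that $\Gamma^{4j-1}_{2j-2}\ne0$ for $j\ge4$. Crowley, Schick, and Steimle~\cite{CSS} proved that $\Gamma^n_{n-6}\ne0$ for $n\ge9$ with $n\equiv1,2\pmod8$. For $n\ge17$, condition \eqref{eq:depth} holds in both cases. So in each of the stated dimensions Theorem~\ref{thm:exotic} applies to some exotic sphere $\Sigma$.

Closed hyperbolic manifolds exist in every dimension, and each has a stably parallelizable finite cover~\cite{Sullivan}. By residual finiteness, a further finite cover $M$ has arbitrarily large injectivity radius. Theorem~\ref{thm:exotic} with $\varepsilon<1$ gives a harmonic homeomorphism $M\to M\#\Sigma$ for negatively curved metrics. On the other hand, Farrell and Jones~\cite{FJ} showed that a stably parallelizable closed hyperbolic manifold of dimension at least five is not diffeomorphic to its connected sum with an exotic sphere.
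\end{proof}

\end{document}
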